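# Needle Collapse and Critical Line Density of a Dipolar Bose-Einstein Condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct collapsing solutions of the three-dimensional dipolar Gross-Pitaevskii equation and determine their profile and rate. They exist at every scattering length $a$ below the dipolar length $a_{dd}$, including the range where the contact interaction is repulsive. The gas implodes radially onto a needle along the magnetic field, which absorbs exactly $\nu_c\approx0.466/(a_{dd}-a)$ atoms per unit length. No collapse of any shape is possible below this line density, and the bound is sharp. Moreover, any long enough cloud whose first cross section to collapse follows the planar log-log law is arbitrarily close, section by section, to one of these solutions.

---

The collapse of a condensate exposes the attractive part of its interactions. Polarized magnetic atoms attract along the field and repel across it, so their collapse is strongly anisotropic. It was first observed with chromium [1,2]. Aikawa *et al.* [3] condensed $^{168}$Er, tuned its scattering length with a low-field Feshbach resonance, and recorded the $d$-wave pattern below a critical field. That work gives neither a criterion for the threshold nor a law for the implosion.

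The shape of a dipolar collapse has been studied by scaling approximations and simulations [4]. The rigorous results rest on virial identities [5–7], which show that a singularity forms without describing it. For attractive contact interactions alone, solutions collapsing on a circle [8] or self-similarly at a point [9] have been constructed. These constructions do not carry over. The dipolar term is nonlocal and of the same order as the contact term, and for $a\ge0$ it supplies all of the attraction. To our knowledge, no collapse of a three-dimensional dipolar gas has a proved profile or rate.

In this Letter, we construct such collapses for every $a<a_{dd}$. This range is optimal, since no collapse occurs for $a\ge a_{dd}$ [6]. We obtain the profile, the rate, the number of atoms that reach the singularity, and a sharp threshold. The advance is theoretical, and we report no measurement.

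We consider free evolution at constant field, the stage in which Ref. [3] places the main dynamics. Positions are $(x,z)$, with $x\in\mathbb R^2$ and the field along $z$. The interaction has Fourier transform $(4\pi\hbar^2/m)(a-a_{dd}+3a_{dd}R)$, where $R=\xi_z^2/|\xi|^2$. We set $\hbar=2m=1$ and write the density as $|\psi|^2/[8\pi(a_{dd}-a)]$. The Gross-Pitaevskii equation becomes

$$i\psi_t+\Delta\psi+|\psi|^2\psi=\eta\,R(|\psi|^2)\psi,\qquad \eta=\frac{3a_{dd}}{a_{dd}-a}.\tag{1}$$

No smallness of $\eta$ is assumed. We compare Eq. (1) with the planar equation

$$if_t+\Delta_xf+|f|^2f=0.\tag{2}$$

Its Townes profile $Q$ is the positive radial decaying solution of $\Delta Q-Q+Q^3=0$. With $\|\cdot\|$ the $L^2$ norm, $\|Q\|^2=\|\nabla Q\|^2\approx11.70$. Let $\nu(t)$ be the maximum over $z$ of the number of atoms per unit length, and put

$$\nu_c=\frac{\|Q\|^2}{8\pi(a_{dd}-a)}.$$

**Theorem 1.** *If an $H^1$ solution of Eq. (1) collapses at a finite time $t_c$, then $\liminf_{t\to t_c}\nu(t)\ge\nu_c$. For every $\nu_1>\nu_c$ there is a collapsing solution with $\nu(t)\le\nu_1$ on $[0,t_c)$.*

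The first assertion is elementary. Since $R\ge0$, the sharp Gagliardo-Nirenberg inequality [10] on each slice bounds the conserved energy:

$$E\ge\|\partial_z\psi\|^2+(1-\nu/\nu_c)\|\nabla_x\psi\|^2 .$$

Collapse requires $\|\nabla\psi\|\to\infty$ [6], so the assertion follows. The second assertion needs control of a solution up to its singularity, which our main result supplies.

We call a Schwartz function a *log-log slice* if its evolution under Eq. (2) blows up in the Merle-Raphaël regime, recalled in Eqs. (5)–(7). This holds for every $g$ with $\|\nabla g\|^2<\frac12\int|g|^4$ and $\|g\|^2<M_*$, where $M_*>\|Q\|^2$ is universal [11].

**Theorem 2.** *Let $Z\mapsto F(\cdot,Z)$ be a smooth, compactly supported family of Schwartz functions on $\mathbb R^2$. Suppose that the shortest lifespan $t_F$ of these slices under Eq. (2) is attained by a log-log slice $F(\cdot,Z_0)$. Given $\vartheta>0$, there is an open interval $I\ni Z_0$ with the following property. For every nonempty compact $K\subset I$ there are a time $t_c\in(t_F-\vartheta,t_F)$ and a smooth family $f(t,x,Z)$ of solutions of Eq. (2) on $[0,t_c)$ such that:*

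*(i) $\sup_Z\|f(0,\cdot,Z)-F(\cdot,Z)\|_{H^2}\le\vartheta$.*

*(ii) For $Z\in K$, $f$ is the evolution of $F(\cdot,Z_0)$, advanced so as to blow up at $t_c$. All other slices are regular at $t_c$.*

*(iii) For all small $\varepsilon>0$, Eq. (1) has a solution $\psi\in C([0,t_c);H^{8/5}(\mathbb R^3))$ with*

$$\sup_{0\le t<t_c}\|\psi(t,x,z)-f(t,x,\varepsilon z)\|_{H^{8/5}(\mathbb R^3)}\le C\varepsilon^{1/2}.\tag{3}$$

The error in Eq. (3) stays uniformly small while the density diverges. As we show after the proof, the needle has a Townes cross section. In physical units its width $\lambda$ and peak density obey

$$\lambda^2\sim\frac{\pi\hbar\,(t_c-t)}{m\,\ln|\ln(t_c-t)|},\qquad n_{\max}\sim\frac{Q(0)^2}{8\pi(a_{dd}-a)\lambda^2}.\tag{4}$$

Our construction borrows several ideas. Lower-dimensional singularities were lifted to higher dimensions in Refs. [8,12], and slice-by-slice collapse appears in formal modulation theory [13]. Flat blow-up times and integration away from the singularity come from Ref. [14]. Here we must also control the nonlocal coupling of the slices and the instability of a needle to axial modulations.

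We first prepare $f$. Choose a smooth map $Z\mapsto\tilde Z$ that equals $Z_0$ on a short interval $I$ and is uniformly close to the identity. Choose a smooth $d$ with $0\le d\le1$ that vanishes exactly on $K$ and equals 1 outside a compact subset of $I$. Put $T(Z)=\theta e^{1-1/d(Z)}$, and let $f(0,\cdot,Z)$ be $F(\cdot,\tilde Z)$ evolved for the time $\theta-T(Z)$. For small $I$ and $\theta$, (i) and (ii) hold with $t_c=t_F-\theta$. For every $j$ and every $\delta>0$ we have $|T^{(j)}|\le C_{j,\delta}T^{1-\delta}$.

For the proof of (iii) we replace $t$ by $t_c-t$ and conjugate, so that the singularity is at $t=0$. For $Z\in I$ we then have

$$f(t,\cdot,Z)=S(\tau),\qquad \tau=t+T(Z),$$

where $S$ is one planar solution, singular at $\tau=0$.

We write $\sigma=8/5$, $\ell(\tau)=1+\ln\ln(3+1/\tau)$, $\langle u,v\rangle=\mathrm{Re}\int\bar uv$ and $\omega(u,v)=\mathrm{Im}\int\bar uv$. The notation $A\lessapprox\tau^p$ means $A\le C_\delta\tau^{p-\delta}$ for every $\delta>0$, and likewise for powers of $t$ or $T$. Constants may depend on $f$ and $\eta$ but not on $\varepsilon$. Linear differential inequalities are derived for smooth data and extend by density in integrated form.

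Our starting point is the known description of $S$ [11,15]. With $ds=d\tau/\lambda^2$ and $y=(x-x(\tau))/\lambda$, as $\tau\to0$,

$$S=\lambda^{-1}e^{i\gamma}\big(e^{ib|y|^2/4}P_b+\zeta\big)(y),\tag{5}$$

$$\lambda^2\sim2\pi\tau/\ell,\qquad b\asymp1/\ell,\tag{6}$$

$$\|\nabla\zeta\|+|\lambda_s/\lambda-b|+|b_s|+|\gamma_s-1|+|x_s/\lambda|\le e^{-c/b}.\tag{7}$$

Here $P_b$ is real, radial and supported in $|y|\le2/b$, and $e^{c|y|}(P_b-Q)\to0$ in $C^3$. It solves

$$\Delta P-P+\tfrac14\beta|y|^2P+P^3=0,\qquad\beta=b^2,\tag{8}$$

up to an error $O(e^{-c/b})$. Furthermore $x(\tau)\to x_*$ and $|S|^2\rightharpoonup\|Q\|^2\delta_{x_*}+|u_*|^2$, with $u_*\in L^2$. These published results use a spectral property verified with numerical assistance [16]. Equation (7) gives $d(\lambda^2/b)/d\tau\to2$, so $b\,ds\sim d\tau/(2\tau)$.

We also need higher derivatives. Related bounds appear in Refs. [15,17], and we include a short proof.

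**Lemma 1.** *For all $j,m$ there is $C$ such that $\|\partial_\tau^j\nabla^mS\|\lesssim\ell^C\tau^{-j-m/2}$.*

*Proof.* Approach the singularity in steps of duration $c\lambda^2$. On each step rescale $S$ to a solution $v$ bounded in $H^1$. Fix $m\ge2$ and let $X=1+\|\nabla^mv\|$ at the start of the step. The local theory bounds the Strichartz norms of $\nabla^jv$, among them $L^3_tL^6_x$, by $CX^{(j-1)_+/(m-1)}$ for $j\le m$.

A derivative $u$ of order $m-1$ solves $iu_t+\Delta u+Wu=G$, with $Wu=2|v|^2u+v^2\bar u$. Every term of $G$ has at least two differentiated factors, so $\|G\|_{L^1H^1}\lesssim X^{(m-2)/(m-1)}$. We use

$$\frac d{dt}\big(\|\nabla u\|^2-\langle Wu,u\rangle\big)=-\langle W_tu,u\rangle+2\langle(\Delta+W)u,iG\rangle,$$

together with $|\langle W_tu,u\rangle|\lesssim\|v_t\|\|v\|_6\|u\|_6^2$ and $|\langle Wu,u\rangle|\lesssim\|u\|\|\nabla u\|$. Thus $\|\nabla^mv\|^2$ gains at most $CX^{2-1/(m-1)}$ in one step.

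The next rescaling multiplies this quantity by at most $1-c'b$, so it decreases whenever $X\ge Cb^{1-m}$. Since $1/b$ is comparable to the monotone function $\ell$, we get $X\lesssim\ell^{m-1}$. Time derivatives follow from Eq. (2). ∎

By interpolation with Eq. (7), $\|\zeta\|_\infty+\|\Delta\zeta\|$ is smaller than any power of $b$. The flatness of $T$ gives, on every slice,

$$\|\partial_Z^i\partial_t^j\nabla_x^mf\|\lessapprox\tau^{-j-m/2}.\tag{9}$$

To correct the slices, we study the linearized operator

$$\mathcal Lw=iw_t+\Delta_xw+2|f|^2w+f^2\bar w .$$

The basic idea is that the number of Bogoliubov quasiparticles is an adiabatic invariant. Only one collective mode grows too fast, and the energy of the slice controls it. The function $Y=\partial_tf$ satisfies $\mathcal LY=0$. Hence, if $\mathcal Lw=G$, the linearized energy $e=\omega(Y,w)$ obeys $e'=-\langle Y,G\rangle$.

**Lemma 2.** *For $\tau\le\tau_0$, with $\tau_0<\theta$ small, there are a Hilbert norm $n$ and a seminorm $q\le n$, depending on $\tau$, such that $\|w\|\lesssim n\lesssim\ell^3\|w\|$. Solutions of $\mathcal Lw=G$ satisfy*

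$$n'\le\frac2\tau n+C\ell^3\|G\|,\tag{10}$$

$$q'\le\frac2{3\tau}q+C\ell^3(\|G\|+|e|),\qquad\|w\|\lesssim q+\ell^3\tau|e|.\tag{11}$$

*Moreover, $\|Y\|\gtrsim1/\tau$.*

*Proof.* Let $P$ be the cubic polynomial in $\beta$, with radial Schwartz coefficients and constant term $Q$, that solves Eq. (8) up to $O(\beta^4)$. Then $P_b-P=O(b^8)$ in every polynomially weighted $H^2$ space [18].

Write $w=\lambda^{-1}e^{i\gamma+ib|y|^2/4}v(s,y)$, which preserves the $L^2$ norm and $\omega$. Put $\Lambda=1+y\cdot\nabla$. For $G=0$,

$$v_s=A_bv+\mathcal Mv+O(b^8)v,\qquad A_bv=L_-\mathrm{Im}\,v-iL_+\mathrm{Re}\,v,$$

where $L_\pm=-\Delta+1-\beta|y|^2/4-(2\pm1)P^2$ and the error is a bounded operator. The operator $\mathcal M$ is a combination of the skew-adjoint operators $i$, $iy$, $\nabla$, $\Lambda$, $i|y|^2$, with coefficients $O(e^{-c/b})$.

The collective modes are

$$g_1=iP,\quad g_2=b\Lambda P,\quad g_3=ib^2|y|^2P,\quad g_4=b^3\partial_\beta P,\quad g_5=\nabla P,\quad g_6=ibyP,$$

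where $g_5$ and $g_6$ each have two components. Differentiating Eq. (8) and commuting it with $y$ and $|y|^2$ gives

$$\begin{aligned}A_bg_1&=0,&A_bg_2&=b(2g_1-g_3),&A_bg_3&=-4bg_2,\\A_bg_4&=-bg_3/4,&A_bg_5&=-bg_6/2,&A_bg_6&=-2bg_5.\end{aligned}$$

The errors are Schwartz functions of size $O(b^6)\|g_j\|$. Thus $A_b$ acts on the span as $bM$, where $M$ is a constant matrix with eigenvalues $\pm2,\pm1,\pm1,0,0$. The eigenvectors for $\pm2$ are $g_\pm=g_1\pm g_2-g_3/2$.

As $b\to0$ the span tends to the generalized kernel of $A_0$. The form $\omega$ is nondegenerate on this kernel. On its $\omega$-orthogonal complement, the energy form of $L_\pm$ at $b=0$ is equivalent to the squared $H^1$ norm [19].

Let $\Pi_b=\Pi_0+O(b^2)$ be the $\omega$-orthogonal projection onto the span. Since $A_b$ is antisymmetric for $\omega$, we have $[A_b,\Pi_b]=O(b^6)$. Writing $v=\sum c_jg_j+v^\perp$, we find $|c|\lesssim b^{-3}\|v\|$ and

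$$c_s=bMc+O(b^3)\|v\|,\qquad v^\perp_s=(A_b+\mathcal M)v^\perp+O_{L^2}(b^6\|v\|).\tag{12}$$

To control $v^\perp$, write the flow of $A_0$ as $i\partial_sV=\mathcal HV$ for $V=(v,\bar v)$. Here $\mathcal H=\sigma_3(1-\Delta)+\mathcal V$, where $\sigma_3=\mathrm{diag}(1,-1)$ and $\mathcal V$ decays exponentially. On $\ker\Pi_0$, $\mathcal H$ is self-adjoint for the energy form and has a spectral gap $(-2g,2g)$. Define $\operatorname{sgn}\mathcal H$ there by the spectral theorem, and as zero on the generalized kernel. The quasiparticle number

$$N(v)=\tfrac12(\sigma_3\operatorname{sgn}\mathcal H\,V,V)=\|v\|^2+\langle\mathcal Kv,v\rangle$$

is nonnegative and conserved by the flow of $A_0$. We have

$$\operatorname{sgn}\mathcal H-\sigma_3=\frac1{2\pi}\sum_\pm\int_{\mathbb R}\big(-\mathcal R_0\mathcal V\mathcal R_0+\mathcal R_0\mathcal V\mathcal R\mathcal V\mathcal R_0\big)\,dr,$$

where $\mathcal R$ and $\mathcal R_0$ are the resolvents of $\mathcal H$ and $\sigma_3(1-\Delta)$ at $\pm g+ir$. On polynomially weighted $L^2$ spaces, $\mathcal R_0=O(\langle r\rangle^{-1})$ and $\nabla\mathcal R_0=O(\langle r\rangle^{-1/2})$. On $L^2$, $\mathcal R=O(\langle r\rangle^{-1})$. Hence $\mathcal K$ is bounded, and so are its products with $y$, $\nabla$, $\Lambda$ and $|y|^2$.

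For $V\in\ker\Pi_0$ put $V'=(1-\Pi_0)\sigma_3V$. The Cauchy-Schwarz inequality for the Hermitian form $N$, which is invariant under $\operatorname{sgn}\mathcal H$, gives

$$\|V\|^2=(\sigma_3V,V')\le2N(V)^{1/2}N(V')^{1/2}\lesssim N(V)^{1/2}\|V\|.$$

Therefore $N(v^\perp)\asymp\|v^\perp\|^2$ for small $b$.

Now $A_b-A_0=i\beta|y|^2/4+O(b^2)$. The unbounded terms in $A_b-A_0+\mathcal M$ are skew-adjoint, so they enter the derivative of $N$ only through $\mathcal K$. Consequently

$$|\partial_sN(v^\perp)^{1/2}|\lesssim b^2\|v\|.\tag{13}$$

Split $c$ into its $g_+$ coordinate $c_+$ and its part $c'$ in the complementary $M$-invariant subspace. On that subspace choose a Euclidean norm in which $M$ has growth rate at most $1.1$. Put $q^2=|c'|^2+N(v^\perp)$ and $n^2=c_+^2+q^2$. Equations (12) and (13), with $b\,ds\sim d\tau/(2\tau)$ and the source restored, give Eq. (10) and

$$q'\le\frac{0.6\,q+o(1)|c_+|}{\tau}+C\ell^3\|G\|.\tag{14}$$

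It remains to eliminate $c_+$. By Eqs. (2), (5) and (8), $\lambda^2Y$ is represented in the variable $v$ by $g_-+O_{L^2}(b^8)$. In particular $\|Y\|\asymp\lambda^{-2}\gtrsim1/\tau$. Integration by parts gives $\omega(g_-,g_+)=-b^3\|yP\|^2$.

Antisymmetry gives $b\,\omega(g_-,(M-2)g_j)=O(b^6)$, and $M-2$ is invertible on the complementary subspace. Hence

$$\lambda^2e=-b^3\|yP\|^2c_++O(b^5)n .$$

It follows that $|c_+|\lesssim\ell^3\tau|e|+b^2q$. With Eq. (14), this proves Eq. (11). ∎

Our next tool expresses that pair creation is ineffective at high momentum.

**Lemma 3.** *Let $iu_t+\Delta u+W(t)u=G$ on $\mathbb R^2$ or $\mathbb R^3$. Assume that $W$ is real-linear and symmetric, with operator norms*

$$\|W\|\lesssim\mu^2,\qquad\|[\partial,W]\|\lesssim\mu^3,\qquad\|[\partial,[\partial,W]]\|+\|W_t\|\lesssim\mu^4.$$

*(a) If $\hat u$ is supported in $|\xi|\ge k\ge C\mu$, there is a norm $H(u)\asymp\|u\|$ with $|H'|\lesssim(\mu^3/k)H+\|G\|$.*

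*(b) Let $\mu\lessapprox\tau^{-1/2}$, where $\tau-t\ge0$ is constant. Then for every $\delta>0$ and $t\le t_c$,*

$$\|u(t)\|_{H^\sigma}\lesssim\|u(0)\|_{H^\sigma}+\int_0^t\|G\|_{H^\sigma}+\sup_{(0,t]}\tau^{-\sigma/2-2\delta}\|u\|.$$

*Proof.* (a) Let $B$ be the antilinear part of $W$, and put

$$H^2=\|u\|^2-\langle Bu,(-\Delta)^{-1}u\rangle.$$

The derivatives of the two terms each contain $2\langle iBu,u\rangle$, and these contributions cancel. The remaining term with $[\Delta,B]$ is $O(\mu^3/k)\|u\|^2$. The terms with $B_t$, or with both $B$ and $W$, are $O(\mu^4/k^2)\|u\|^2$. The source contributes $O(\|G\|\|u\|)$.

(b) Apply (a) to the dyadic pieces $\Delta_ku$ with $k\ge k_*=C\tau^{-1/2-\delta}$. Write $\Delta_k$ as an average of translations and expand the translates of $W$ to second order. This gives

$$\|[\Delta_k,W]u\|\lesssim\frac{\mu^3}k\|\tilde\Delta_ku\|+\frac{\mu^4}{k^2}\|u\|,$$

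where $\tilde\Delta_k$ projects onto the same annulus. Put $X^2=\sum_{k\ge k_*}k^{2\sigma}H(\Delta_ku)^2$. Since $\sigma<2$,

$$X'\lesssim\frac{\mu^3}{k_*}\big(X+k_*^\sigma\|u\|\big)+\|G\|_{H^\sigma},$$

and $\mu^3/k_*\lesssim\tau^{-1+\delta/2}$ is integrable. As $k_*$ decreases, each new piece adds at most $Ck_*^\sigma\|u\|$ to $X$. These additions are bounded by a geometric series times the stated supremum. Gronwall's inequality and $\|u\|_{H^\sigma}\lesssim X+k_*^\sigma\|u\|$ finish the proof. ∎

We can now invert $\mathcal L$ on all slices at once. To avoid working at the singular time, we shift $f$ by a small time $\alpha>0$. The slices exist slightly beyond $t_c$ by the local theory. The shift replaces $T$ by $T+\alpha$ and preserves Eq. (9), and all bounds below are uniform in $\alpha$.

On a slice we use the norm $|g|_\tau=\|g\|+\tau^{\sigma/2}\|g\|_{\dot H^\sigma}$. By scaling,

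$$\|g\|_\infty\lesssim\tau^{-1/2}|g|_\tau,\qquad|gg'g''|_\tau\lesssim\tau^{-1}|g|_\tau|g'|_\tau|g''|_\tau.\tag{15}$$

With suprema over $0<t\le t_c$, $Z\in\mathbb R$ and $j\le654$, define

$$\|w\|_{\mathcal X}=\sup\,\langle Z\rangle\,\tau^{-9/10}|\partial_Z^jw|_\tau,\qquad\|G\|_{\mathcal Y}=\sup\,\langle Z\rangle\,t^{1/20}|\partial_Z^jG|_t .$$

Sources are measured with $t$ rather than $\tau$, so that operators mixing different slices can act on them.

**Lemma 4.** *The operator $\mathcal L$ has a bounded linear right inverse from $\mathcal Y$ to $\mathcal X$.*

*Proof.* Put $e(t)=\int_t^{t_c}\langle Y,G\rangle\,dt'$, and take $\chi\in C_c^\infty(I)$ equal to 1 near $K$. Solve $\mathcal Lw=G$ from

$$w(0)=\chi\,e(0)\,iY(0)/\|Y(0)\|^2 .$$

Wherever $\tau$ is bounded below, Gronwall's inequality suffices. Near $K$ our choice gives $\omega(Y,w)=e$ at all times.

Normalize $\|G\|_{\mathcal Y}=1$. Then $|e|\lessapprox\tau^{-1/20}$ and $|w(0)|_T\lessapprox T^{19/20}$. For $t'\le t$ we have $\tau/\tau'\le t/t'$, so Eq. (11) gives

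$$\|w\|\lessapprox\Big(\frac\tau T\Big)^{2/3}T^{19/20}+\int_0^t\Big(\frac t{t'}\Big)^{2/3}t'^{-1/20}dt'+\tau^{19/20}\lessapprox\tau^{19/20}.$$

Since $\|G\|_{H^\sigma}\lesssim t^{-17/20}$, Lemma 3(b) improves this to $|w|_\tau\lessapprox\tau^{19/20}$.

We treat $w_j=\partial_Z^jw$ by induction. By Eqs. (9) and (15), differentiating the coefficients of $\mathcal L$ adds a source of size $|\cdot|_\tau\lessapprox\tau^{-1/20}$. Differentiating $\omega(Y,w)=e$ gives $|\omega(Y,w_j)|\lessapprox\tau^{-1/20}$. Differentiating the initial value gives $|w_j(0)|_T\lessapprox T^{19/20}$. The same argument therefore yields $|w_j|_\tau\lessapprox\tau^{19/20}$. ∎

Next we restore the coupling between slices at low axial momentum. Let $\Theta=\chi_0(D_z/\kappa)$, where $\chi_0$ is a smooth even cutoff equal to 1 near zero and $\kappa=\varepsilon(\varepsilon t)^{-1/50}$. With $Z=\varepsilon z$, we seek $\varphi=f+w$ satisfying

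$$i\varphi_t+\Delta_x\varphi+|\varphi|^2\varphi=-\Theta\partial_z^2\varphi+\eta\Phi\varphi,\qquad\Phi=\Theta R|\varphi|^2.\tag{16}$$

Suppose that $\|w\|_{\mathcal X}\le\varepsilon^{1/2}$, so that $\langle Z\rangle|\partial_Z^j\varphi|_t\lessapprox t^0$. The operator $\Theta\partial_z^2$ is a convolution in $Z$ whose weighted $L^1$ norm is $O(\kappa^2)$. The first term on the right of Eq. (16) is therefore $O(\varepsilon)$ in $\mathcal Y$.

For the dipolar term we take the Fourier transform in $x$ only. At transverse momentum $p$,

$$R=-\partial_z^2(p^2-\partial_z^2)^{-1}=1-p^2(p^2-\partial_z^2)^{-1}.$$

The inverse has a kernel of $L^1$ norm $p^{-2}$, so $\Theta R$ has norm $\lesssim\min(1,\kappa^2/p^2)$ on $L^\infty_z$. Applying the Cauchy-Schwarz inequality to the transform of $|\varphi|^2$, we obtain

$$|\partial_Z^j\hat\Phi(p,Z)|\le C_\delta t^{-\delta}\min(1,\kappa^2/p^2)\,\langle\sqrt t\,p\rangle^{-\sigma}.$$

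Integration over $p$ gives

$$\|\partial_Z^j\Phi\|_\infty+t^{(\sigma-1)/2}\|\partial_Z^j\Phi\|_{\dot H^\sigma_x}\le C_\delta\kappa^2(\varepsilon t)^{-\delta}.$$

By the fractional product rule and Eq. (15), $\Phi\varphi$ is also $O(\varepsilon)$ in $\mathcal Y$.

The terms of $|\varphi|^2\varphi$ that are quadratic or cubic in $w$ are $O(\|w\|_{\mathcal X}^2)$ in $\mathcal Y$, again by Eq. (15). All these estimates are multilinear, so they also give a Lipschitz constant $O(\varepsilon^{1/2})$. Lemma 4 and the contraction principle now solve Eq. (16), with

$$\|w\|_{\mathcal X}\lesssim\varepsilon,\qquad\sup_t\|w\|_{H^\sigma(\mathbb R^3)}\lesssim\varepsilon^{1/2}.\tag{17}$$

The second bound uses $9/10>\sigma/2$. Here and below, three-dimensional norms refer to $(x,z)$.

The function $\varphi$ solves Eq. (1) up to the residual

$$\mathcal E=(1-\Theta)\partial_z^2\varphi-\eta\,\varphi\,(1-\Theta)R|\varphi|^2.$$

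We have $\|\partial_Z^j\varphi\|_{H^\sigma(\mathbb R^3)}\lesssim(\varepsilon t)^{-1}$ for $j\le652$. The factor $1-\Theta$ gains $(\varepsilon t)^{1/50}$ for each $Z$ derivative. Using 650 derivatives and the algebra property of $H^\sigma(\mathbb R^3)$, we find

$$\|\mathcal E\|_{H^\sigma}\lesssim(\varepsilon t)^{10}.\tag{18}$$

To remove this residual we must face the axial instability. Its growth rate is a priori bounded only by a multiple of $\|f\|_\infty^2\asymp\ell/t$, which would overwhelm any power of $t$. The key observation is that each axial momentum can grow this fast only during a short stage of the collapse. Put

$$W_0u=2|f|^2u+f^2\bar u-2\eta fR\,\mathrm{Re}(\bar fu).$$

By Lemma 1 and Eq. (9), $W_0$ satisfies the hypotheses of Lemma 3 on $\mathbb R^3$ with $\mu=\ell(t)^Ct^{-1/2}$. In addition, $\|[\partial_z,W_0]\|\lessapprox t^{-1}$.

We also use

$$\|Rg\|^2\lesssim\|g\|_{L^2_zL^1_x}\|\partial_zg\|.\tag{19}$$

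Indeed, transverse momenta below $p$ contribute at most $Cp\|g\|_{L^2_zL^1_x}$ to $\|Rg\|$, and the others contribute at most $\|\partial_zg\|/p$. Optimizing over $p$ gives Eq. (19).

**Lemma 5.** *If $iu_t+\Delta u+W_0u=G$, $u(0)=0$ and $\|G\|\le Ct^{-5/6}\|u\|+At^{10}$, then $\|u(t)\|\lesssim At^6$.*

*Proof.* Consider a window $h^2\le t\le h$ with $h$ small. Throughout it, $\ell(t)$ is comparable to $\ell=\ell(h)$.

Take a smooth dyadic partition $\sum_km_k(\xi_z)^2=1$ with $k\ge h^{-1/8}$, whose first piece contains all lower momenta. Then $u_k=m_k(D_z)u$ solves the same equation with source $G_k=m_kG-[m_k,W_0]u$. The commutator has norm $\lessapprox k^{-1}t^{-1}$, and $h^{1/8}\le t^{1/16}$. Hence

$$\Big(\sum_k\|G_k\|^2\Big)^{1/2}\lesssim t^{-19/20}\|u\|+At^{10}.\tag{20}$$

Let $D$ be a large fixed power of $\ell$. Each piece passes through at most three stages.

While $k^2t\le1/D$, we measure $u_k$ by the $L^2_z$ norm of $n$. On slices with $T\ge\tau_0/2$, where the coefficients are bounded, we use the plain $L^2$ norm instead of $n$. We treat $\partial_z^2u_k$ and the dipolar part of $W_0u_k$ as sources in Eq. (10). Since $\|\partial_z(\bar fu_k)\|\lesssim\mu k\|u_k\|$, Eq. (19) bounds them by $C(k^2+\mu^{3/2}k^{1/2})\|u_k\|$. For large $D$ the total growth rate is at most $3/t$.

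While $1/D\le k^2t\le D$, we use the $L^2$ norm and the crude rate $C\mu^2$. The amplification over this stage is at most $\exp(C\ell^{2C}\ln D)=h^{-o(1)}$.

While $k^2t\ge D$, Lemma 3(a) gives the rate $C\mu^3/k\le1/t$. The lowest piece never reaches this stage.

The changes of norm cost only powers of $\ell$. Therefore, uniformly in $k$,

$$t^{-3}\|u_k(t)\|\le h^{-o(1)}\Big(h^{-6}\|u_k(h^2)\|+\int_{h^2}^tt'^{-3}\|G_k\|\,dt'\Big).$$

We sum in $\ell^2$ over $k$ and insert Eq. (20). The term containing $u$ is absorbed, because $h^{1/20-o(1)}\to0$. For all $h$ below a fixed $t_1$ we obtain

$$\|u(h)\|\le h^{-4}\big(\|u(h^2)\|+Ah^{10}\big).$$

For fixed $\alpha$ the operator $W_0$ is bounded up to $t=0$, so $\|u(t)\|=O_\alpha(t^{11})$. Iterating along $h=t,t^2,t^4,\dots$ therefore leaves no remainder, and

$$\|u(t)\|\le A\sum_{j\ge0}t^{4+2^{j+1}}\lesssim At^6.$$

For $t\ge t_1$, Gronwall's inequality applies. ∎

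To complete the proof of Theorem 2, let $\psi=\varphi+u$ solve Eq. (1) with $u(0)=0$. It exists as long as its $H^\sigma$ norm stays bounded. Apart from $\mathcal E$ and $\eta R(|f|^2)u$, the source $G$ in the equation for $u$ consists of trilinear terms in $f$, $w$ and $u$. Each contains $u$ and at most one factor $f$.

Localizing to unit slabs in $z$ and using Eq. (9), we see that multiplication by $f$ has norm $\lessapprox t^{-4/5}$ on both $L^2$ and $H^\sigma$. Equation (19) and $\Delta R=\partial_z^2$ give $\|R|f|^2\|_{H^2}\lessapprox t^{-1/2}$. Thus, while $\|u\|_{H^\sigma}\le1$, Eqs. (17) and (18) yield

$$\|G\|_{H^r}\lesssim t^{-5/6}\|u\|_{H^r}+(\varepsilon t)^{10},\qquad r=0,\sigma .$$

Lemma 5 gives $\|u\|\lesssim\varepsilon^{10}t^6$. Lemma 3(b) with $\tau=t$ and Gronwall's inequality then give $\|u\|_{H^\sigma}\lesssim\varepsilon^{10}$. For small $\varepsilon$ this closes the bootstrap. Hence $\psi$ exists on $[0,t_c]$, and $\|\psi-f\|_{H^\sigma}\lesssim\varepsilon^{1/2}$ uniformly in $\alpha$.

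Finally let $\alpha\to0$. On compact subsets of $(0,t_c]$ the solutions are bounded in $H^\sigma$ and Lipschitz in $H^{\sigma-2}$. A subsequence converges locally uniformly, and weakly in $H^\sigma$ at each time. Then $R|\psi|^2$ converges weakly in $L^2$, so the limit solves Eq. (1). It obeys Eq. (3) and is continuous in $H^\sigma$ by Duhamel's formula. Undoing the time reversal proves Theorem 2. ∎

We now read off the physical properties of the collapse. The norm in Eq. (3) controls the error in $H^1$, $L^\infty$, $L^\infty_zL^2_x$ and $L^2_zL^\infty_x$. The density therefore diverges exactly at the heights $z\in K/\varepsilon$. There the rescaled cross section converges uniformly to $Q$, up to a phase, and Eqs. (5) and (6) give Eq. (4). By the scaling and translation symmetries of Eq. (1), any nonempty compact set of heights occurs.

Let $L=|K|/\varepsilon$ be the length of the needle. Each slice in $K$ concentrates the mass $\|Q\|^2$ at $x_*$. The other slices and the error concentrate nothing. By dominated convergence, the number of atoms reaching the singular line is

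$$N_{\rm collapse}=\nu_cL .$$

For $L>0$ this is a *strong* collapse, involving a finite fraction of the cloud. Since $\lambda(t)/\lambda(t+T)$ is bounded and tends to zero off $K$, we also have

$$\|\nabla_x\psi\|^2\sim L\|Q\|^2/\lambda^2 .$$

In contrast, Eq. (9) shows that $\|\partial_z\psi\|$ grows more slowly than any power of $1/(t_c-t)$. Asymptotically all of the kinetic energy lies in the plane perpendicular to the field. This is in qualitative agreement with the radial implosion reported for elongated chromium clouds [2].

To finish Theorem 1, take $F=A(Z)Q(x)$, with $A\ge0$ smooth and compactly supported and

$$1<\max A^2<\min\big(\nu_1/\nu_c,\;M_*/\|Q\|^2\big).$$

Slices with $A<1$ are global [10], and those with $A=1$ are standing waves. Slices with $A>1$ have planar energy $(A^2-A^4)\|Q\|^2<0$, so they are log-log slices. The lifespan is lower semicontinuous in $Z$ and therefore attains its minimum, and Theorem 2 applies. Each slice of $f$ conserves its mass, so Eq. (3) gives $\nu(t)\le\nu_1$ for small $\varepsilon$. ∎

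In this example $\int(A^2-A^4)\,dZ$ may be positive. The total energy is then positive and of order $1/\varepsilon$. The collapse is triggered locally, far outside the reach of a negative-energy criterion.

For $^{168}$Er, $a_{dd}\approx66\,a_0$, with $a_0$ the Bohr radius. At a zero crossing of the scattering length this gives $\nu_c\approx130$ atoms per micrometer. Near an isolated resonance, write $a=a_{\rm bg}[1-\Delta_B/(B-B_0)]$ with $a_{\rm bg}>a_{dd}$ and $\Delta_B>0$. For $B>B_0$, Theorem 1 identifies the critical field for clouds whose line density never exceeds $\nu$:

$$B_c=B_0+\frac{\Delta_B}{1-a_c/a_{\rm bg}},\qquad a_c=a_{dd}-\frac{\|Q\|^2}{8\pi\nu}.$$

No such cloud collapses above $B_c$, and some do at every field between $B_0$ and $B_c$.

These statements concern the mean-field equation. In a real gas, three-body loss and quantum fluctuations eventually stop the implosion [1,20]. We have not shown that the needle is stable under axial perturbations, and we do not derive the later explosion that completes the cloverleaf pattern.

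In conclusion, we have constructed dipolar collapses with a proved profile and rate throughout the range $a<a_{dd}$. The same line density $\nu_c$ is the sharp threshold for collapse and the number of atoms that the needle absorbs per unit length. Elongated erbium condensates near a low-field resonance offer a natural setting in which to test this value.

---

[1] T. Lahaye *et al.*, Phys. Rev. Lett. **101**, 080401 (2008).

[2] J. Metz *et al.*, New J. Phys. **11**, 055032 (2009).

[3] K. Aikawa, A. Frisch, M. Mark, S. Baier, A. Rietzler, R. Grimm, and F. Ferlaino, Phys. Rev. Lett. **108**, 210401 (2012).

[4] C. Ticknor *et al.*, arXiv:0809.4294; N. G. Parker *et al.*, arXiv:0810.2028; J. R. Taylor and B. Ilan, arXiv:1805.01110.

[5] P. M. Lushnikov, Phys. Rev. A **66**, 051601 (2002); **82**, 023615 (2010).

[6] R. Carles, P. A. Markowich, and C. Sparber, Nonlinearity **21**, 2569 (2008).

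[7] J. Bellazzini and L. Jeanjean, arXiv:1410.4767; J. Bellazzini and L. Forcella, arXiv:2005.02894 and arXiv:2110.04566.

[8] J. Holmer and S. Roudenko, arXiv:1002.2407; I. Zwiers, arXiv:1002.1267. Both build on P. Raphaël, Duke Math. J. **134**, 199 (2006).

[9] R. Donninger and B. Schörkhuber, arXiv:2406.16597.

[10] M. I. Weinstein, Commun. Math. Phys. **87**, 567 (1983). The inequality is $\frac12\int|g|^4\le\|g\|^2\|\nabla g\|^2/\|Q\|^2$ on $\mathbb R^2$.

[11] F. Merle and P. Raphaël, Geom. Funct. Anal. **13**, 591 (2003); Invent. Math. **156**, 565 (2004); Ann. Math. **161**, 157 (2005); Commun. Math. Phys. **253**, 675 (2005); J. Amer. Math. Soc. **19**, 37 (2006).

[12] F. Merle, P. Raphaël, and J. Szeftel, arXiv:1709.04939.

[13] G. Fibich and G. Papanicolaou, SIAM J. Appl. Math. **60**, 183 (1999).

[14] T. Cazenave, Y. Martel, and L. Zhao, arXiv:1812.03949; T. Cazenave, Z. Han, and Y. Martel, arXiv:1906.02983. The compactness step goes back to F. Merle, Commun. Math. Phys. **129**, 223 (1990).

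[15] The pointwise bounds are collected in F. Planchon and P. Raphaël, Ann. Henri Poincaré **8**, 1177 (2007); J. Colliander and P. Raphaël, Math. Ann. **345**, 307 (2009); C. Fan, Ann. Inst. H. Poincaré C **34**, 1429 (2017). Our signs reflect the time reversal.

[16] G. Fibich, F. Merle, and P. Raphaël, Physica D **220**, 1 (2006).

[17] P. Raphaël and J. Szeftel, Commun. Math. Phys. **290**, 973 (2009).

[18] The operator $-\Delta+1-3Q^2$ is invertible on radial functions [19], also with polynomial weights. This determines the coefficients of $P$ successively. For $g=P_b-P$, subtracting the two equations gives $(-\Delta+1-3Q^2)g=\frac14b^2|y|^2g+o(1)g+O(b^8)$. Hence $\|\langle y\rangle^mg\|_{H^2}\lesssim b^2\|\langle y\rangle^{m+2}g\|+b^8$. All these norms are bounded, so four iterations give the claim.

[19] M. I. Weinstein, SIAM J. Math. Anal. **16**, 472 (1985); M. K. Kwong, Arch. Rational Mech. Anal. **105**, 243 (1989).

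[20] L. Chomaz *et al.*, Phys. Rev. X **6**, 041039 (2016).
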